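\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}
\newtheorem{ex}[prop]{Example}
\newtheorem{notation}[prop]{Notation}

\newcommand{\X}{\mathcal{X}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Cstar}{\mathbb{C}^\times}
\newcommand{\bt}{\mathbf{t}}
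\newcommand{\bd}{\mathbf{d}}
\newcommand{\fb}{\mathbf{f}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\gl}{gl}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{A Universal Mirror Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\X$ be a smooth Deligne--Mumford stack whose coarse moduli space is projective over an affine variety. We classify the extensions of the virtual classes of maps to $\X$ across base points that satisfy the splitting axiom. Each extension has an $I$-function. We prove that this $I$-function lies on Givental's Lagrangian cone, that it determines the extension in every genus, and that every point of the cone arises in this way.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper determines all the ways in which the Gromov--Witten theory of a smooth Deligne--Mumford stack $\X$ can be extended to maps with base points. The mirror theorems of Givental \cite{Giv96,Giv98} and of Coates--Corti--Iritani--Tseng \cite{CCIT} say that a hypergeometric series, the $I$-function, lies on the Lagrangian cone $\sL_\X$ that encodes the genus-zero invariants of $\X$. The $I$-function comes from spaces of polynomial maps, or quasimaps, attached to a presentation of $\X$ as a quotient. Different presentations give different $I$-functions: a toric stack has one for every extended stacky fan. Yet they all lie on the same cone. We show that two formal properties account for this, and that no presentation is needed.

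By a \emph{quasimap theory} of $\X$ we mean a system of homology classes on stacks of quasimaps that agree with the usual virtual classes where there are no base points, and that split when the domain curve acquires a rational tail. The classes need not come from a moduli problem or an obstruction theory, and they need not be algebraic or of pure dimension. Informally, our result is that the $I$-function gives a bijection
\[
\{\text{quasimap theories of $\X$}\}\ \xrightarrow{\ \sim\ }\ \{\text{points of $\sL_\X$}\}
\]
with an explicit inverse. Theorem~\ref{thm:main} gives the exact formulation.

This has several consequences. To prove that a series lies on $\sL_\X$ it suffices to exhibit classes with these two properties, and this method is complete, since every point of $\sL_\X$ admits such classes. A quasimap theory given only in genus zero extends uniquely to all genera (Corollary~\ref{cor:genus}). The all-genus wall-crossing formula of Ciocan-Fontanine--Kim holds for every quasimap theory (Corollary~\ref{cor:wall}), and it is the restriction of a single identity on the Artin stack of all quasimaps, with no stability condition imposed. A Fano manifold with no curves of anticanonical degree one has exactly one quasimap theory of the expected dimension (Corollary~\ref{cor:Fano}).

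The proof in \cite{CCIT} characterizes $\sL_\X$ by localizing with respect to a torus that acts on $\X$. In general there is no such torus, and we use instead a symmetry that every base point has: after the domain curve is degenerated, the base point sits on a rational tail which can be rotated. This makes the Euler class of the normal bundle to the corresponding stratum a non-zero-divisor. The use of such Euler classes to detect a cohomology class stratum by stratum is due to Atiyah--Bott \cite{AB}, and Teleman applied it to nodes in his classification of semisimple field theories \cite{Tel}. Our degeneration is a family over $[\mathbb{A}^1/\Cstar]$, as in Halpern-Leistner's theory of instability \cite{HL}. Rotatable tails carrying a base point also appear in Zhou's master space \cite{Zhou} and in Stephens' stack of strictly semistable quasimaps \cite{Ste}.

The closest earlier results concern the quotient of an affine local complete intersection by a reductive group. There quasimap spaces carry virtual classes \cite{CFKM,CCFK}. The mirror theorem and the wall-crossing formula for those classes were conjectured, and proved in many cases, by Ciocan-Fontanine--Kim and their collaborators \cite{CFK1,CCFK,CFK2}. They were proved in general by Zhou \cite{Zhou}; see also Wang \cite{Wang}. Our argument gives another proof of these theorems. What is new is the mirror theorem for arbitrary systems of classes, the uniqueness statement, the converse, and the identity on the whole Artin stack. Two older ideas point in the same direction: the Euler data of Lian--Liu--Yau \cite{LLY}, which axiomatize a gluing identity in the presence of a torus action on the target, and Bertram's decomposition of the mirror transformation into boundary contributions \cite{Ber}. Our theorem is a classification. It does not produce a closed formula for the Gromov--Witten invariants of an arbitrary target.

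Sections~\ref{sec:GW} and~\ref{sec:quasimaps} fix our conventions on Gromov--Witten theory and on stacks of quasimaps. Quasimap theories and their $I$-functions are defined in Section~\ref{sec:theories}, and Section~\ref{sec:main} contains Theorem~\ref{thm:main} and its corollaries. Section~\ref{sec:criterion} gives a criterion for a homology class on a stack of quasimaps to vanish. We deduce Theorem~\ref{thm:main} from this criterion in Section~\ref{sec:proof}.

\section{Gromov--Witten Theory}\label{sec:GW}

We work over $\CC$. Fix an algebraic torus $\TT$ and a commutative $\QQ$-algebra $\Lambda$. The torus may be trivial. We never localize with respect to it, and include it only so as to cover equivariant theories.

\subsection{Homology of Stacks}

For an Artin stack $\fY$ of finite type with $\TT$-action, let $H_\bullet(\fY)$ be the direct sum of the even-degree $\TT$-equivariant Borel--Moore homology groups of $\fY$ with coefficients in $\Lambda$. If $\fY$ is only locally of finite type we take, in each degree, the inverse limit over invariant open substacks of finite type. We use the following standard properties; see \cite{Khan}.
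\begin{itemize}
\item[(H1)] There are push-forwards along proper morphisms of Deligne--Mumford type, smooth pull-backs, exterior products, and cap products with cohomology classes. If $a$ is a regular embedding or a morphism between smooth stacks, and $\fY$ is a stack over the target of $a$, there is a Gysin map $a^!\colon H_\bullet(\fY)\to H_\bullet(a^*\fY)$, where $a^*\fY$ is the fibre product. These operations satisfy the usual compatibilities, including the self-intersection formula.
\item[(H2)] If $\fY$ is of finite type, a class that vanishes on an open substack is pushed forward from the closed complement.
\item[(H3)] Pull-back to the total space of a vector bundle is an isomorphism, inverse to the Gysin map of the zero section. If $\fY$ is of finite type then $H_\bullet(\fY\times B\Cstar)=H_\bullet(\fY)[z]$, where $z$ is the first Chern class of the universal line bundle.
\end{itemize}

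\subsection{Maps to an Orbifold}\label{sec:target}

Let $\X$ be a smooth separated Deligne--Mumford stack of finite type with $\TT$-action. We assume that its coarse moduli space $X$ has an equivariant closed embedding
\[
X\subset P:=\PP(V)\times A,
\]
where $V$ and $A$ are representations of $\TT$, and we fix such an embedding. Every smooth projective variety, and every toric stack considered in \cite{CCIT}, is of this form. Let $I\X$ be the inertia stack, $\inv$ its involution, and
\[
H:=H^{\mathrm{even}}_\TT(I\X;\Lambda)\cong H_\bullet(I\X)
\]
the even Chen--Ruan cohomology. For $\beta\in H_2(X;\ZZ)$ write $|\beta|$ for the degree of $\sO(1)$ on $\beta$. Fix a homomorphism $\beta\mapsto Q^\beta$ from $H_2(X;\ZZ)$ to $\Lambda^\times$.

Let $\fM_{g,n}$ be the stack of connected $n$-pointed prestable curves of genus $g$. Let $\fM_{g,n}(\X,\beta)$ be the Artin stack of representable maps of degree $\beta$ from twisted prestable curves to $\X$, with sections of the marked gerbes. It has evaluation maps $\ev_i$ to $I\X$ and a weighted virtual class $[\fM_{g,n}(\X,\beta)]^w$, normalized as in \cite{Ts,CCIT}. Stable maps form an open substack $\Mbar_{g,n}(\X,\beta)$, which is proper over $A$ \cite{AV}. We write $\psi_i$ for the cotangent class of the coarse curve at the $i$th marking.

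\subsection{Givental's Cone}

Let $q$ be a formal variable and set $\sH:=H(\!(z^{-1})\!)[\![q]\!]$. Consider a series
\begin{equation}\label{eq:t}
\bt(z)=\sum_{d\ge1}q^d\,t_d(z),\qquad t_d(z)\in H[z].
\end{equation}
Write $\bt(\psi_i)$ for the class obtained by pulling back the coefficients of $\bt$ along $\ev_i$ and substituting $\psi_i$ for $z$. Define $\fb_\bt\in\sH$ by
\begin{equation}\label{eq:cone}
\fb_\bt(z)=-z+\bt(z)+\sum_{m,\beta}\frac{q^{|\beta|}Q^\beta}{m!}\inv^*\ev_{1*}\left(\frac{\prod_{i=2}^{m+1}\bt(\psi_i)}{-z-\psi_1}\cap[\Mbar_{0,m+1}(\X,\beta)]^w\right),
\end{equation}
where the fraction is expanded in $z^{-1}$. A \emph{point of the Lagrangian cone} $\sL_\X$ is an element of $\sH$ of the form $\fb_\bt$. These are the $\Lambda[\![q]\!]$-valued points of Givental's cone \cite{Giv04}, \cite[Section~2.3]{CCIT}, with Novikov variables $q^{|\beta|}Q^\beta$. The series $\bt$ is recovered from the non-negative powers of $z$ in $\fb_\bt$.

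\begin{rmk}\label{rmk:triangular}
Every term of the sum in \eqref{eq:cone} has $|\beta|\ge1$ or $m\ge2$. Thus the coefficient of $q^d$ in $\fb_\bt$ is $t_d$ plus a function of $t_1,\dots,t_{d-1}$.
\end{rmk}

\section{Stacks of Quasimaps}\label{sec:quasimaps}

\subsection{Basics}

A \emph{quasimap} of degree $d$ from a pointed prestable curve $C$ to $P$ consists of a line bundle $L$ of degree $d$ on $C$, a section $s\in H^0(C,L)\otimes V$, and a point of $A$. The zero scheme of $s$ is required to be finite and disjoint from the nodes and markings. It is called the \emph{base divisor}. Its points are the \emph{base points}, and their multiplicities are their \emph{lengths}. Quasimaps form an Artin stack $\fP_{g,n,d}$, which is representable, separated and of finite type over $\fM_{g,n}$ \cite{CFKM}. Using evaluation at the markings and the proper map $I\X\to P$, set
\[
\fQ_{g,n,d}:=\fP_{g,n,d}\times_{P^n}(I\X)^n.
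\]
Thus $\fQ_{g,n,d}$ parametrizes quasimaps with a lift of each marking to $I\X$. We do not require the quasimap to land in $X$. Let $\fQ^{<e}_{g,n,d}$ be the open substack on which every base point has length less than $e$, and let $\fQ^\circ_{g,n,d}=\fQ^{<1}_{g,n,d}$ be the locus with no base points.

Passing to coarse moduli spaces defines a morphism $\pi\colon\fM_{g,n}(\X,\beta)\to\fQ^\circ_{g,n,|\beta|}$. It is proper and of Deligne--Mumford type. This can be checked smooth-locally on the target, where we can add untwisted markings to make the maps stable and then apply \cite{AV}. Define
\begin{equation}\label{eq:Phi}
\Phi_{g,n,d}:=\sum_{|\beta|=d}Q^\beta\,\pi_*[\fM_{g,n}(\X,\beta)]^w\in H_\bullet(\fQ^\circ_{g,n,d}).
\end{equation}

\subsection{Gluing}

Let
\[
a\colon\fM_{g_1,n_1+1}\times\fM_{g_2,n_2+1}\to\fM_{g,n}
\]
be a map that glues two curves along their last markings. A point of $a^*\fQ_{g,n,d}$ is a pair of quasimaps, of degrees $d_1+d_2=d$, which take the same value in $P$ at the node. Forgetting the lift at the node gives a proper map
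\[
\gl\colon\fQ_{g_1,n_1+1,d_1}\times_{I\X}\fQ_{g_2,n_2+1,d_2}\to a^*\fQ_{g,n,d},
\]
where the fibre product is formed using $\ev_{n_1+1}$ and $\inv\circ\ev_{n_2+1}$. For classes $\gamma_1,\gamma_2$ on the two factors, write
\[
\gamma_1\circ\gamma_2:=\gl_*\Delta^!(\gamma_1\times\gamma_2),\qquad\Delta=(\mathrm{id},\inv)\colon I\X\to I\X\times I\X.
\]
We need two standard facts about $\Phi$, besides its symmetry in the markings. The first is the splitting axiom
\begin{equation}\label{eq:split}
a^!\Phi_{g,n,d}=\sum_{d_1+d_2=d}\Phi_{g_1,n_1+1,d_1}\circ\Phi_{g_2,n_2+1,d_2}.
\end{equation}
See \cite{Beh} and \cite[Section~5.3]{AGV}; the proof there compares obstruction theories over the stack of twisted curves and makes no use of stability. The second is that, over the locus of smooth curves, $\Phi_{0,2,0}$ is the class of $\Delta$. It is therefore a unit for $\circ$. The weights in the virtual classes are chosen so that both statements hold without further factors.

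\subsection{Quasimaps from the Projective Line}\label{sec:line}

Let $E$ be the universal line bundle on $B\Cstar$, with $c_1(E)=z$. Adding a marked point at infinity to $E$ defines a map $j\colon B\Cstar\to\fM_{0,1}$. Let $u$ be a fibre co-ordinate on $E$. A quasimap of degree $d$ from this curve can be written as
\[
x_0+x_1u^{-1}+\dots+x_du^{-d},\qquad x_k\in V,\quad x_0\ne0,
\]
up to a common scalar. Hence $j^*\fQ_{0,1,d}$ is the total space of the vector bundle
\[
Z_d:=\bigoplus_{k=1}^dV\otimes\sO(1)\otimes E^{\otimes k}
\]
over $I\X\times B\Cstar$. Its Euler class $e_d\in H[z]$ has a non-zero rational number as leading coefficient, and so is invertible in $H(\!(z^{-1})\!)$.

For $d\ge1$ the quasimaps with a base point of length $d$ are those of the form $x_0(1-v/u)^d$ with $v\in E$. They form the image of a closed embedding
\begin{equation}\label{eq:iota}
\iota\colon E\to Z_d
\end{equation}
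of smooth stacks over $I\X\times B\Cstar$. The map $\iota$ is not linear, but it preserves zero sections. Along the zero section its normal bundle has Euler class $e_d/z$.

\subsection{Contracting Rational Tails}\label{sec:contract}

Let $C'$ be a prestable curve with markings $p_1,\dots,p_{n+m}$. A \emph{tail} of $C'$ is a connected subcurve of genus zero that meets the rest of $C'$ in one node and contains none of $p_1,\dots,p_n$. Let $\fC$ be the stack of pairs $(C',\rho)$, where $\rho\colon C'\to C$ is a map to an $n$-pointed prestable curve that contracts a collection of disjoint tails and is an isomorphism elsewhere. Such a contraction extends uniquely to any infinitesimal deformation of $C'$, so $\fC$ is \'etale over $\fM_{g,n+m}$. It is smooth over $\fM_{g,n}$.

Let $\bd=(d_0;d_1,\dots,d_m)$ with $d_0\ge0$ and $d_1,\dots,d_m\ge1$, and put $|\bd|=\sum_{i=0}^md_i$. Let
\[
\fK_{g,n,\bd}\subset\fQ^\circ_{g,n+m,d_0}\times_{\fM_{g,n+m}}\fC
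\]
be the open substack on which the map $f\colon C'\to P$ is stable along every component contracted by $\rho$. Set $L'=f^*\sO(1)\otimes\sO(\sum_{i\ge1}d_ip_{n+i})$, with the section of $L'\otimes V$ induced by $f$. The \emph{weight} of a tail is the degree of $L'$ on it. Every contracted tail has positive weight, by stability.

Replacing each contracted tail by a base point whose length is its weight gives a morphism
\[
c\colon\fK_{g,n,\bd}\to\fQ_{g,n,|\bd|},
\]
as in \cite{Giv96,PR,CFK2}. In families it is constructed as follows. We have $R^1\rho_*L'=0$, and $F=\rho_*L'$ is flat over the base and commutes with base change. The sheaf $F$ is a line bundle away from the images of the tails. Near those images $C$ is smooth over the base, so $F$ has a two-term locally free resolution. There is thus a canonical map $F\to\det F$, and we take $L=\det F$ with the induced section.

\begin{lem}\label{lem:proper}
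The morphism $c$ is proper and of Deligne--Mumford type.
\end{lem}

\begin{proof}
Since $I\X\to P$ is proper, we may ignore the lifts of the markings. Fix a family of curves $C$. Then $\fK_{g,n,\bd}$ is open in the stack of genus-$g$ stable maps to $P\times C$ that have degree $(d_0,[C])$ and whose first $n$ markings lie over the markings of $C$. So $c$ is separated, of finite type and of Deligne--Mumford type.

Consider a quasimap over a discrete valuation ring whose generic fibre lifts to $\fK_{g,n,\bd}$, and take the limit of the lift as a stable map to $P\times C$. Let $C^\circ\subset C$ be the complement of the base locus. Over the generic fibre of $C^\circ$ the map $\rho$ is an isomorphism, because contracted tails have positive weight. So the image of the limit over $C^\circ$ lies in the graph of $C^\circ\to P$. Moreover the last $m$ markings lie over the base locus. A positive-dimensional fibre of $\rho$ over $C^\circ$ would therefore be a rational tree that is contracted in $P\times C$ and has at most two markings or points of attachment. This contradicts stability. As $C^\circ$ contains all nodes and markings of $C$, the limit lies in $\fK_{g,n,\bd}$. Its image under $c$ is the given quasimap, since $\fP_{g,n,|\bd|}$ is separated over $\fM_{g,n}$.
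\end{proof}

\section{Quasimap Theories}\label{sec:theories}

\begin{defn}
A \emph{quasimap theory} of $\X$ is a collection $\Omega$ of classes
\[
\Omega_{g,n,d}\in H_\bullet(\fQ_{g,n,d}),\qquad g,n,d\ge0,
\]
with the following two properties.
\begin{itemize}
\item[(T1)] The restriction of $\Omega_{g,n,d}$ to $\fQ^\circ_{g,n,d}$ is $\Phi_{g,n,d}$.
\item[(T2)] For the map $a\colon\fM_{g,n+1}\times\fM_{0,1}\to\fM_{g,n}$ that attaches a rational tail,
\[
a^!\Omega_{g,n,d}=\sum_{d_1+d_2=d}\Omega_{g,n+1,d_1}\circ\Omega_{0,1,d_2}.
\]
\end{itemize}
A \emph{genus-zero quasimap theory} is such a collection defined only for $g=0$.
\end{defn}

\begin{defn}
By (H3), the class $j^!\Omega_{0,1,d}\in H_\bullet(Z_d)$ is the pull-back of a unique polynomial $P_d\in H[z]$. The \emph{$I$-function} of $\Omega$ is
\[
I_\Omega(q,z):=z\sum_{d\ge0}q^d\,\frac{\inv^*P_d}{e_d}\in\sH.
\]
\end{defn}

Property (T1) gives $P_0=1$, so that $I_\Omega=z+O(q)$.

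\begin{ex}\label{ex:GIT}
Suppose that $\X=[W^{ss}/G]$, where $W$ is an affine local complete intersection, $G$ is reductive, and $W^{ss}=W^s$ is smooth. Embed $X$ in $P$ using sections of a power of the linearization that vanish exactly on the unstable locus. A quasimap to $[W/G]$ then induces a quasimap to $P$ with the same base points. The resulting map of stacks is proper, as one sees by adding markings and applying the properness theorem of \cite{CCFK}. Push forward the weighted virtual classes, recording their degrees in the coefficient ring $\Lambda$. A quasimap without base points is a map, which gives (T1), and (T2) is the splitting property of these virtual classes. Up to the factor $z$, the series $I_\Omega$ is the small $I$-function of \cite{CFK1,CCFK}. For the quotient presentation of a toric stack given by an $S$-extended stacky fan, it is the $S$-extended $I$-function of \cite{CCIT} at $t=0$.
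\end{ex}

\begin{defn}
For $\bt$ as in \eqref{eq:t}, define
\begin{equation}\label{eq:Omegat}
\Omega^\bt_{g,n,d}:=\sum_{m\ge0}\frac1{m!}\sum_{\substack{\bd=(d_0;d_1,\dots,d_m)\\|\bd|=d}}c_*\left(\prod_{i=1}^mt_{d_i}(\psi_{n+i})\cap\Phi_{g,n+m,d_0}\right).
\end{equation}
The class in brackets is pulled back to $\fK_{g,n,\bd}$ along the \'etale map to $\fQ^\circ_{g,n+m,d_0}$. The sum is finite.
\end{defn}

\section{Universal Mirror Theorem}\label{sec:main}

We can now state our main result.

\begin{thm}[Universal Mirror Theorem]\label{thm:main}
Let $\X$ be a smooth Deligne--Mumford stack as in Section~\ref{sec:target}.
\begin{enumerate}
\item For every quasimap theory $\Omega$ of $\X$, the series $I_\Omega(q,-z)$ is a point of the Lagrangian cone $\sL_\X$.
\item The map $\Omega\mapsto I_\Omega(q,-z)$ is a bijection from the set of quasimap theories of $\X$ to the set of points of $\sL_\X$.
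\item The inverse bijection sends $\fb_\bt$ to $\Omega^\bt$. In particular, if $-z+\bt(z)$ is the part of $I_\Omega(q,-z)$ with non-negative powers of $z$, then
\[
\Omega_{g,n,d}=\Omega^\bt_{g,n,d}\quad\text{in }H_\bullet(\fQ_{g,n,d})
\]
for all $g$, $n$ and $d$.
\end{enumerate}
The same statements hold for genus-zero quasimap theories.
\end{thm}

\begin{cor}\label{cor:genus}
Every genus-zero quasimap theory extends uniquely to a quasimap theory. The classes of any quasimap theory are symmetric in the markings, and they are supported on quasimaps that land in $X$.
\end{cor}

\begin{proof}
Both kinds of theory are classified by the points of $\sL_\X$, and the classes \eqref{eq:Omegat} have the stated properties.
\end{proof}

Let $\epsilon>0$ be rational. Recall from \cite{CFKM} that a quasimap is \emph{$\epsilon$-stable} if $\omega_C(\sum p_i)\otimes L^{\otimes\epsilon}$ is ample and every base point has length at most $1/\epsilon$. Such quasimaps form an open Deligne--Mumford substack $\fQ^\epsilon_{g,n,d}\subset\fQ_{g,n,d}$.

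\begin{cor}\label{cor:wall}
Let $\Omega$ and $\bt$ be as in Theorem~\ref{thm:main}(3), and suppose that $2g-2+n\ge0$. The restriction of $\Omega_{g,n,d}$ to $\fQ^\epsilon_{g,n,d}$ is
\[
\sum_{m,\beta}\ \sum_{\substack{1\le d_1,\dots,d_m\le1/\epsilon\\|\beta|+\sum d_i=d}}\frac{Q^\beta}{m!}\,c^\epsilon_*\left(\prod_{i=1}^mt_{d_i}(\psi_{n+i})\cap[\Mbar_{g,n+m}(\X,\beta)]^w\right).
\]
Here $c^\epsilon$ passes to coarse moduli spaces, replaces $p_{n+i}$ by a base point of length $d_i$, and contracts the maximal tails of weight at most $1/\epsilon$.
\end{cor}

\begin{proof}
The preimage of $\fQ^\epsilon_{g,n,d}$ in $\fK_{g,n,\bd}$ is empty unless $d_i\le1/\epsilon$ for all $i\ge1$. In that case a point lies in the preimage exactly when $f$ is a stable map and $\rho$ contracts the maximal tails of weight at most $1/\epsilon$. These tails are disjoint, because $(g,n)\ne(0,0)$. So the \'etale map to $\fQ^\circ_{g,n+m,d_0}$ identifies the preimage with the locus of stable maps. Now restrict \eqref{eq:Omegat}.
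\end{proof}

Suppose next that $\X=X$ is a projective manifold, $\TT$ is trivial and $\Lambda=\QQ[H_2(X;\ZZ)]$. Say that $\Omega$ \emph{has the expected dimension} if the coefficient of $Q^\beta$ in $\Omega_{g,n,d}$ vanishes unless $\beta$ is effective or zero with $|\beta|=d$, and has complex dimension $(\dim X-3)(1-g)+n+c_1(X)\cdot\beta$.

\begin{cor}\label{cor:Fano}
Let $X$ be a Fano manifold. Its quasimap theories of the expected dimension are the $\Omega^\bt$ with $\bt=\sum a_\beta q^{|\beta|}Q^\beta\cdot1$, where $a_\beta\in\QQ$ and $\beta$ runs over effective classes with $c_1(X)\cdot\beta=1$. If there are no such classes then there is exactly one such theory.
\end{cor}

\begin{proof}
If $\Omega$ has the expected dimension then the coefficient of $Q^\beta$ in $I_\Omega$ is homogeneous of degree $1-c_1(X)\cdot\beta$, where $z$ has degree one. For $\beta\ne0$ this degree is at most zero, so $\bt$ has the stated form. Conversely, for such $\bt$ each extra marking in \eqref{eq:Omegat} raises the dimension by $1=c_1(X)\cdot\beta$.
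\end{proof}

\begin{rmk}
Applied to Example~\ref{ex:GIT}, Theorem~\ref{thm:main}(1) gives the mirror theorems of \cite{CCIT,CCFK,Zhou} for small $I$-functions. The variables $t$ of \cite{CCIT} are restored by the String and Divisor Equations. Corollary~\ref{cor:wall} becomes the formula conjectured in \cite{CFK2} and proved in \cite{Zhou}. Theorem~\ref{thm:main}(3) says more even in this case, since it can be pulled back to any family of prestable curves over a smooth base, equivariantly for any group that acts on the family.
\end{rmk}

The rest of the paper proves Theorem~\ref{thm:main}. The main step is Theorem~\ref{thm:criterion}.

\section{Homology Classes on Stacks of Quasimaps}\label{sec:criterion}

A homology class can vanish near every stratum of a stratification without being zero. We show in this Section that, for the stratification by base points, a class is nevertheless detected on quasimaps whose base points have been moved on to rational tails. Fix $g$, $n$ and $d$, and write $\fQ=\fQ_{g,n,d}$.

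\begin{notation}\label{not:lambda}
Let $\lambda=(\lambda_1\ge\dots\ge\lambda_k)$ be a partition, possibly empty, with $|\lambda|=\sum\lambda_i\le d$. Set
\[
W_\lambda:=\fQ^\circ_{g,n,d-|\lambda|}\times_{\fM_{g,n}}\fM_{g,n+k}.
\]
This parametrizes maps with $k$ further markings $y_1,\dots,y_k$, which carry no lift to $I\X$. The group $\Aut\lambda$ of permutations preserving $\lambda$ acts on $W_\lambda$. Twisting by the divisor $\sum\lambda_iy_i$ defines a map $i_\lambda\colon W_\lambda\to\fQ$. Let
\[
a_k\colon\fM_{g,n+k}\times(B\Cstar)^k\to\fM_{g,n}
\]
be the map that attaches at $y_i$ the one-pointed curve of Section~\ref{sec:line} defined by the $i$th line bundle $E_i$. Let $Z_\lambda\subset a_k^*\fQ$ be the open substack on which the $i$th tail has degree $\lambda_i$ and every base point lies on one of these $k$ tails. As in Section~\ref{sec:line}, $Z_\lambda$ is the vector bundle
\begin{equation}\label{eq:Zlambda}
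\bigoplus_{i=1}^k\bigoplus_{l=1}^{\lambda_i}V\otimes\ev_{y_i}^*\sO(1)\otimes E_i^{\otimes l}
\end{equation}
over $W_\lambda\times(B\Cstar)^k$. For $\delta\in H_\bullet(\fQ)$, put
\[
\delta_\lambda:=(a_k^!\delta)|_{Z_\lambda}.
\]
When $\lambda$ is empty, $\delta_\lambda$ is the restriction of $\delta$ to $\fQ^\circ$.
\end{notation}

\begin{thm}\label{thm:criterion}
Let $\delta\in H_\bullet(\fQ)$ and $e\ge1$. Then $\delta$ vanishes on $\fQ^{<e}$ if and only if $\delta_\lambda=0$ for every partition $\lambda$ all of whose parts are less than $e$.
\end{thm}

\begin{proof}
For such $\lambda$ the stack $Z_\lambda$ maps to $\fQ^{<e}$, so the condition is necessary. Suppose conversely that it holds.

\medskip
\emph{Step 1: the stratification.} For $\ell\ge1$ and $1\le k\le\ell+1$, let $U_{\ell,k}\subset\fQ^{<e}$ be the locus on which the base divisor either has degree less than $\ell$, or has degree $\ell$ and at least $k$ distinct points. In a one-parameter family, the base divisor of the limit contains the limit of the base divisors. Hence $U_{\ell,k}$ is open. These substacks form a finite filtration of $\fQ^{<e}$:
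\[
\fQ^\circ=U_{1,2}\subset U_{1,1}=U_{2,3}\subset U_{2,2}\subset U_{2,1}=U_{3,4}\subset\cdots
\]
We know that $\delta$ vanishes on $\fQ^\circ$. We assume that it vanishes on $U_{\ell,k+1}$, and show that it vanishes on $U:=U_{\ell,k}$.

Let $\lambda$ run over the partitions of $\ell$ into $k$ parts, all less than $e$. The maps $i_\lambda$ induce
\[
\coprod_\lambda\,[W_\lambda/\Aut\lambda]\to U,
\]
with image $U\setminus U_{\ell,k+1}$. This is a monomorphism, because the base divisor of $i_\lambda(f,y)$ is $\sum\lambda_iy_i$, and in characteristic zero this divisor determines the points $y_i$ up to $\Aut\lambda$, also in families. It is proper, because in a limit that remains in $U$ no base points can appear or collide. So it is a closed embedding.

Fix $\nu\ge0$. The locus of curves with at most $\nu+k$ nodes is of finite type. By (H2), over this locus we can write
\begin{equation}\label{eq:support}
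\delta|_U=\sum_\lambda i_{\lambda*}\alpha_\lambda
\end{equation}
for some $\Aut\lambda$-invariant classes $\alpha_\lambda$ on $W_\lambda$. We will show that each $\alpha_\lambda$ vanishes over the locus of curves with at most $\nu$ nodes. Since $\nu$ is arbitrary, this suffices.

Fix $\lambda$. Let $\fM\subset\fM_{g,n+k}$ be the locus of curves with at most $\nu$ nodes, and let $W$ be the part of $W_\lambda$ over $\fM$.

\medskip
\emph{Step 2: degenerating the curve.} Let $C\to\fM$ be the universal curve. Blow up $C\times\mathbb{A}^1$ along the loci $y_i\times\{0\}$, and take the strict transforms of all $n+k$ sections. The result is a family of prestable curves with at most $\nu+k$ nodes, and it is equivariant for the scaling action on $\mathbb{A}^1$. Writing $\Theta=[\mathbb{A}^1/\Cstar]$, we obtain a morphism of smooth stacks
\[
b\colon\fM\times\Theta\to\fM_{g,n+k}.
\]
Over the open point of $\Theta$, the map $b$ is the inclusion of $\fM$. Let $b_0$ be the restriction of $b$ to $B:=\fM\times B\Cstar$. The curve classified by $b_0$ is $C$ with a projective line attached at each $y_i$. The complement of the node in the $i$th line is the total space of a line bundle $E_i$ on $B$, and the new $i$th marking is its zero section. The bundle $E_i$ is the tangent line to $C$ at $y_i$ twisted by a generator of the character group of $\Cstar$. We choose the sign of $z$ so that
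\[
c_1(E_i)=z-\psi_{n+i}.
\]

In $b^*W_\lambda$, consider the open substack on which the map has degree zero on each of the $k$ new lines. Such a map factors uniquely through the blow-down, so this open substack is $W\times\Theta$. Define
\[
\tilde\alpha:=(b^!\alpha_\lambda)|_{W\times\Theta},\qquad
\gamma:=(b_0^!\alpha_\lambda)|_{W\times B\Cstar}\in H_\bullet(W)[z].
\]
The stack $W\times\Theta$ is a line bundle over $W\times B\Cstar$, and $\gamma$ is the Gysin restriction of $\tilde\alpha$ to the zero section. By (H3), $\tilde\alpha$ is the pull-back of $\gamma$. On the other hand, the restriction of $\tilde\alpha$ to the open substack $W\subset W\times\Theta$ is $\alpha_\lambda|_W$. It therefore suffices to show that $\gamma=0$.

\medskip
\emph{Step 3: computing $\delta_\lambda$.} Let $a\colon B\to\fM_{g,n}$ be $b_0$ followed by the map that forgets the last $k$ markings. Then $a=a_k\circ\kappa$, where $\kappa\colon B\to\fM_{g,n+k}\times(B\Cstar)^k$ classifies $C$ and the $E_i$. Let $Z=\kappa^*Z_\lambda$. This is an open substack of $a^*\fQ$ and a vector bundle over $W\times B\Cstar$.

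Consider a point of $Z$. The base divisor has degree at most $\lambda_i$ on the $i$th line and is empty elsewhere. So its degree is at most $\ell$. If its degree is $\ell$ then it meets every line, and so has at least $k$ points. Hence $Z\subset a^*U$. If the base divisor has degree $\ell$ and exactly $k$ points, then it has one point of length $\lambda_i$ on the $i$th line. It follows that the terms of \eqref{eq:support} indexed by other partitions do not meet $Z$.

The fibre product $\fM_{g,n+k}\times_{\fM_{g,n}}B$ parametrizes $k$ distinct non-special points on the curve classified by $a$. It contains the total space of $\bigoplus E_i$ as the open substack on which the $i$th point lies on the $i$th line. By the previous paragraph, the preimage of $Z$ in $a^*W_\lambda$ consists of $|\Aut\lambda|$ copies, permuted by $\Aut\lambda$, of the vector bundle
\[
p\colon\mathbf{E}:=\bigoplus_{i=1}^kE_i\longrightarrow W\times B\Cstar.
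\]
Each copy maps to $Z$ by the product $\iota$ of the embeddings \eqref{eq:iota}.

Since $\fM_{g,n+k}\to\fM_{g,n}$ is smooth, functoriality of Gysin maps shows that the restriction of $(a^!\alpha_\lambda)|_{\mathbf{E}}$ to the zero section is $(b_0^!\alpha_\lambda)|_{W\times B\Cstar}=\gamma$. Thus $(a^!\alpha_\lambda)|_{\mathbf{E}}=p^*\gamma$, by (H3). Applying $a^!$ to \eqref{eq:support} and restricting to $Z$, we find
\begin{equation}\label{eq:key}
0=\kappa^!\delta_\lambda=(a^!\delta)|_Z=|\Aut\lambda|\;\iota_*p^*\gamma.
\end{equation}

\medskip
\emph{Step 4: the Euler class.} The map $\iota\colon\mathbf{E}\to Z$ is a closed embedding of stacks that are smooth over $W\times B\Cstar$, and so it is a regular embedding. Let $N$ be its normal bundle restricted to the zero section. Apply $\iota^!$ to \eqref{eq:key} and restrict to the zero section. The self-intersection formula gives
\[
e(N)\cap\gamma=0\quad\text{in }H_\bullet(W)[z].
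\]
The bundle $N$ is a quotient of the bundle $Z$. By \eqref{eq:Zlambda}, all the $\Cstar$-weights of $Z$ are positive. So $e(N)$ is a polynomial in $z$ whose leading coefficient is a positive integer, and multiplication by $e(N)$ is injective on $H_\bullet(W)[z]$. Hence $\gamma=0$, which completes the induction.
\end{proof}

\begin{rmk}
The proof needs the whole stack of prestable curves. The curves in Step~2 are unstable, and it is their automorphisms that make $e(N)$ a non-zero-divisor. On a proper Deligne--Mumford stack of $\epsilon$-stable quasimaps, every non-equivariant Euler class of positive degree is nilpotent.
\end{rmk}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Theorem~\ref{thm:main} follows from three Propositions.

\begin{prop}\label{prop:theory}
For every $\bt$ as in \eqref{eq:t}, the classes $\Omega^\bt$ form a quasimap theory.
\end{prop}

\begin{prop}\label{prop:I}
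We have $I_{\Omega^\bt}(q,-z)=\fb_\bt(z)$.
\end{prop}

\begin{prop}\label{prop:rigid}
Let $\Omega$ and $\Omega'$ be two quasimap theories, or two genus-zero quasimap theories. Suppose that $I_\Omega\equiv I_{\Omega'}$ modulo $q^e$, where $e\ge1$. Then:
\begin{enumerate}
\item $\Omega_{g,n,d}$ and $\Omega'_{g,n,d}$ agree on $\fQ^{<e}_{g,n,d}$ whenever they are defined;
\item the coefficient of $q^e$ in $I_\Omega-I_{\Omega'}$ is a polynomial in $z$.
\end{enumerate}
\end{prop}

Granting these, let $\Omega$ be a quasimap theory or a genus-zero quasimap theory. We construct $\bt$ with $I_\Omega(q,-z)=\fb_\bt(z)$ one coefficient at a time. Suppose that $\bt=\sum_{d<e}q^dt_d$ satisfies this equation modulo $q^e$; for $e=1$ we take $\bt=0$. Apply Proposition~\ref{prop:rigid}(2) to $\Omega$ and $\Omega^\bt$, using Propositions~\ref{prop:theory} and~\ref{prop:I}. It shows that the coefficient of $q^e$ in $I_\Omega(q,-z)-\fb_\bt(z)$ is a polynomial $t_e\in H[z]$. By Remark~\ref{rmk:triangular}, adding $q^et_e$ to $\bt$ makes the equation hold modulo $q^{e+1}$. This proves part~(1) of the Theorem.

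For the resulting $\bt$, the theories $\Omega$ and $\Omega^\bt$ have the same $I$-function. Proposition~\ref{prop:rigid}(1) with $e>d$ gives $\Omega_{g,n,d}=\Omega^\bt_{g,n,d}$. Together with Propositions~\ref{prop:theory} and~\ref{prop:I}, this proves parts~(2) and~(3). It remains to prove the Propositions.

\subsection{Splitting for the Classes $\Omega^\bt$}

We prove Proposition~\ref{prop:theory}. Every extra marking and every contracted tail produces a base point. So over $\fQ^\circ_{g,n,d}$ only the term $m=0$ of \eqref{eq:Omegat} survives, and there $c$ is an isomorphism. This gives (T1).

Let $a$ be the gluing map in (T2). A point of $a^*\fC$ is a contraction $\rho\colon C'\to C$ together with a decomposition of $C$ at a node. Since $\rho$ is an isomorphism near that node, both $C'$ and $\rho$ decompose too. Thus $a^*\fC$ is a disjoint union of products $\fC_1\times\fC_2$ of stacks of contractions, indexed by the ways to distribute the last $m$ markings between the two sides.

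Fix one distribution, with $m_1$ markings on the first side and $m_2$ on the second, and let
\[
a'\colon\fM_{g,n+m_1+1}\times\fM_{0,m_2+1}\to\fM_{g,n+m}
\]
be the corresponding gluing map. Then $\fC_1\times\fC_2$ is an open substack of $a'^*\fC$ as well as of $a^*\fC$. Because $\fC$ is smooth over both $\fM_{g,n}$ and $\fM_{g,n+m}$, on this open substack both $a^!$ and $a'^!$ agree with the Gysin map of $\fC_1\times\fC_2\to\fC$. So \eqref{eq:split} computes the effect of $a^!$ on the pull-back of $\Phi_{g,n+m,d_0}$ to $\fK_{g,n,\bd}$.

The class $t_{d_i}(\psi_{n+i})$ is pulled back from the side that carries $p_{n+i}$. The map $c$ is performed separately on the two sides, and it commutes with evaluation at the node. Finally, there are $m!/(m_1!\,m_2!)$ distributions with given $m_1$ and $m_2$. Since Gysin maps commute with proper push-forward, summing over all terms gives
\[
a^!\Omega^\bt_{g,n,d}=\sum_{d'+d''=d}\Omega^\bt_{g,n+1,d'}\circ\Omega^\bt_{0,1,d''}.
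\]
This is (T2), and Proposition~\ref{prop:theory} is proved.

\subsection{The $I$-Function of $\Omega^\bt$}

We prove Proposition~\ref{prop:I} by Givental's graph space calculation \cite{Giv96}. The stack $j^*\fK_{0,1,\bd}$ is the quotient by $\Cstar$ of
\[
G\times_{P^{m+1}}(I\X)^{m+1}.
\]
Here $G$ is the moduli stack of $(m+1)$-pointed genus-zero stable maps to $P\times\PP^1$ of degree $(d_0,1)$, such that the projection to $\PP^1$ is an isomorphism near $\infty$ and the first marking lies over $\infty$. The group $\Cstar$ acts on $\PP^1$ with tangent weight $z$ at $0$. Since $P$ is convex, $G$ is a smooth Deligne--Mumford stack.

Let $i\colon F\to G$ be the fixed locus and let $N$ be its normal bundle. By the localization theorem and the self-intersection formula, every class $\gamma$ on $j^*\fK_{0,1,\bd}$ equals $i_*(i^!\gamma/e(N))$ once we pass to Laurent series in $z^{-1}$. The proper map $c$ sends the locus over $F$ to the zero section of $Z_d$, where $d=|\bd|$, by evaluation at the first marking. So the polynomial that represents $c_*\gamma$ is
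\[
e_d\cdot\ev_{1*}\big(i^!\gamma/e(N)\big).
\]
We apply this to the classes in \eqref{eq:Omegat}. At a fixed point, all of the degree $d_0$ and the last $m$ markings lie over $0\in\PP^1$. There are three cases.
\begin{itemize}
\item If $(d_0,m)=(0,0)$, the contribution to $P_0/e_0$ is $1$.
\item If $(d_0,m)=(0,1)$, the curve is $\PP^1$ with its second marking at $0$. Here $e(N)=z$ and $\psi_2=-z$. Since $\Phi_{0,2,0}$ is the class of $\Delta$, the contribution to $P_d/e_d$ is $\inv^*t_d(-z)/z$.
\item Otherwise $F=\Mbar_{0,m+1}(P,d_0)$, attached at $0$ to a contracted copy of $\PP^1$. Smoothing the node and moving it away from $0$ give $e(N)=z(z-\psi_1)$. By \eqref{eq:split}, the class $i^!\Phi_{0,m+1,d_0}$ is $\Phi_{0,2,0}\circ\Phi_{0,m+1,d_0}=\Phi_{0,m+1,d_0}$, restricted to stable maps. The contribution to $P_d/e_d$ is therefore
\[
\sum_{|\beta|=d_0}\frac{Q^\beta}{m!}\ev_{1*}\left(\frac{\prod_{i=1}^mt_{d_i}(\psi_{i+1})}{z(z-\psi_1)}\cap[\Mbar_{0,m+1}(\X,\beta)]^w\right).
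\]
\end{itemize}
Multiply each contribution by $zq^d$, apply $\inv^*$, sum, and replace $z$ by $-z$. The result is \eqref{eq:cone}. Proposition~\ref{prop:I} is proved.

\subsection{Rigidity of Quasimap Theories}

We prove Proposition~\ref{prop:rigid}. Let $P_d$ and $P'_d$ be the polynomials attached to $\Omega$ and $\Omega'$. By hypothesis, $P_d=P'_d$ for $d<e$.

Let $\lambda$ be a partition with $k$ parts, all less than $e$. Apply (T2) $k$ times, pull back each tail along $j$, and restrict to $Z_\lambda$. On $Z_\lambda$ the main curve has no base points, so (T1) gives
\[
(\Omega_{g,n,d})_\lambda=\Phi_{g,n+k,d-|\lambda|}\circ j^!\Omega_{0,1,\lambda_k}\circ\dots\circ j^!\Omega_{0,1,\lambda_1},
\]
where the $i$th tail is glued at the $(n+i)$th marking. The right-hand side depends only on $\Phi$ and on $P_{\lambda_1},\dots,P_{\lambda_k}$. So it is the same for $\Omega$ and $\Omega'$. Theorem~\ref{thm:criterion}, applied to $\delta=\Omega_{g,n,d}-\Omega'_{g,n,d}$, now gives part~(1).

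Take $(g,n,d)=(0,1,e)$ and pull back along $j$. By part~(1), the class $j^!\delta$ on $Z_e$ vanishes away from the quasimaps with a base point of length $e$. These form the image of the embedding $\iota\colon E\to Z_e$ in \eqref{eq:iota}. By (H2) and (H3), $j^!\delta$ is the push-forward along $\iota$ of the pull-back of some $\gamma\in H[z]$. Restricting to the zero section gives
\[
P_e-P'_e=\gamma\cdot\frac{e_e}{z}.
\]
So the coefficient of $q^e$ in $I_\Omega-I_{\Omega'}$ is the polynomial $\inv^*\gamma$. This proves part~(2), and with it Theorem~\ref{thm:main}.

\end{document}
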